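# Higher-order Delsarte Dual LPs Beyond the Delsarte Rate: Oscillation, Linearity and Separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known upper bound on the rate of binary codes of relative distance $\delta$, linear or not, is the asymptotic optimum $R_D(\delta)$ of Delsarte's linear program, recently determined by Salmon. For linear codes, the higher-order Delsarte LPs strengthen this program. Coregliano, Jeronimo, Jones, Linial and Loyfer constructed dual solutions for them that approximately match the first MRRW bound, which is larger than $R_D(\delta)$.

We prove that for every $\delta\in(0,1/2)$, the rate of binary linear codes is strictly smaller than $R_D(\delta)$. The improvement is certified at level $\lceil\alpha n\rceil$ of the hierarchy, for any fixed $\alpha>0$. On an interval of distances, it is already certified at a constant level of the partial Fourier hierarchy. The proof shows that near-optimal solutions of Delsarte's program must oscillate in a way that linearity forbids.

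## 1 Introduction

The rate-versus-distance problem asks for the largest asymptotic rate of binary codes of relative distance $\delta$. It is open even for linear codes, whose optimal rate we denote by $R_{\rm Lin}(\delta)$.

The strongest upper bounds come from Delsarte's linear program [Del73]. The dual solutions of [MRRW77] stood until 2026, when they were improved by OpenAI [OAI26], by Alrabiah and Guruswami [AG26], and by Gay, Jeronimo and Liu [GJL26]. Salmon [Sal26a, Sal26b] then computed the exact rate $R_D(\delta)$ of the program. For example, $R_D(\delta_\pi)=1/2$ at $\delta_\pi=\frac12-\frac1\pi$. No further exponential progress can come from Delsarte's program alone, and to our knowledge $R_D$ is also the best bound known for linear codes.

The higher-order Delsarte LPs [CJJ22, LL23] add constraints that express linearity, and they are exact at level $n$ [CJJ23]. The main theorem of Coregliano, Jeronimo, Jones, Linial and Loyfer [CJJLL25] constructs dual solutions at each constant level for $\epsilon$-balanced linear codes. Their rate is $1+o_\epsilon(1)$ times the first MRRW bound. These authors also showed how to lift dual solutions between levels, so the rate $R_D$ is available at every level. They asked whether higher levels can improve on lifted solutions. Roeling [Roe26] reports an obstruction to improving MRRW within their single-configuration construction.

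### 1.1 Our Contributions

Our main result is a bound beyond Delsarte's program at every distance.

**Theorem 1.1** (Linear codes; Corollary 7.2). *For every $\delta\in(0,1/2)$, we have $R_{\rm Lin}(\delta)<R_D(\delta)$.*

For instance, linear codes of relative distance $\frac12-\frac1\pi$ have rate bounded away from $1/2$. The hierarchies certify the improvement well below their completeness level.

**Theorem 1.2** (Higher-order dual solutions; informal version of Theorems 7.1 and 7.3).

1. *For every $\delta\in(0,1/2)$ and $\alpha>0$, all levels $\ell\ge\alpha n$ have dual feasible solutions of rate at most $R_D(\delta)-c$, where $c=c(\delta,\alpha)>0$.*
2. *For every $\delta$ in an interval $(\delta_\pi,\delta_1)$, some constant level of the partial Fourier hierarchy has dual feasible solutions of rate strictly below $R_D(\delta)$.*

These solutions are also feasible for $\epsilon$-balanced codes with $\delta=(1-\epsilon)/2$, for which Delsarte's program still has rate $R_D(\delta)$ (Proposition 4.5). Both theorems rest on a structural fact about level 1.

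**Theorem 1.3** (Oscillation; informal version of Theorem 5.1). *If a solution of Delsarte's program has rate $R_D(\delta)-o(1)$, then its weight distribution, or that of its Fourier transform, oscillates near weight $n/2$ with relative amplitude $e^{-o(n)}$, at a frequency determined by $\delta$.*

**Remark 1.4.** We do not estimate the gain, and we do not claim a better leading constant as $\epsilon\to0$. Unlike those of [CJJLL25], our dual solutions come from LP duality and are not in closed form. Outside the interval in Theorem 1.2, we do not know whether a constant level suffices.

The potential of Section 4.1 solves the obstacle problem introduced in [Sal26b], which builds on [Sal26a] and [OAI26, Chapter 1]. Proposition 4.5 is Salmon's theorem. We reprove it because we need finer estimates and the balanced version, and the lower-bound argument is his. Saddle-point positivity was used for self-dual codes by Rains [Rai03]. Differencing functions of the Hamming weight appears in Ward's work on divisible codes [War90] and, through Gowers norms [Gow01], in the correlation bounds of Viola and Wigderson [VW08].

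### 1.2 Organization

Section 2 recalls the programs, and Section 3 outlines the proofs. Section 4 gives a priori bounds at level 1. Section 5 proves that near-optimal solutions oscillate, and Section 6 proves that linear ones do not. Section 7 derives the dual solutions, and Section 8 lists open questions. Notation is collected in Appendix A.

## 2 The Hierarchies in Brief

Fix $\delta\in(0,1/2)$. A matrix $X\in\mathbb F_2^{\ell\times n}$ is *valid* if every nonzero word in its row span has weight at least $\delta n$. Level $\ell$ of the hierarchy of [CJJ22] is

$$\max\Big\{\sum_X F(X)\ :\ F(0)=1,\ F\ge0,\ \widehat F\ge0,\ F=0\text{ on invalid matrices}\Big\}.$$

Its dual is

$$\min\big\{g(0)\ :\ \mathbb E g=1,\ \widehat g\ge0,\ g\le0\text{ on nonzero valid matrices}\big\}.$$

A linear code $C$ of distance at least $\delta n$ gives the primal solution $\mathbf 1_{C^\ell}$, of value $|C|^\ell$. The *rate* of a solution of value $V$ is $(\log_2V)/(\ell n)$. Level 1 is Delsarte's program, and $R_D(\delta)$ is the limit of its optimal rate.

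The *partial Fourier hierarchy* [LL23] adds further constraints. For all $M\in\mathrm{GL}_\ell(\mathbb F_2)$ and $k\le\ell$, the Fourier transform of $X\mapsto F(MX)$ in the first $k$ rows must be non-negative. In both hierarchies, averaging lets us assume that $F$ is $\mathrm{GL}_\ell(\mathbb F_2)$-invariant.

We write $\mathcal K$ for the cone generated by the level 1 solutions:

$$\mathcal K=\{f:\mathbb F_2^n\to\mathbb R\ :\ f\ge0,\ \widehat f\ge0,\ f(x)=0\text{ for }0<|x|<\delta n\}.$$

## 3 Overview of the Proofs

**Potentials.** A radial dual solution is encoded by a polynomial of degree $n$. Optimal solutions have size about $e^{nu}$ for an explicit subharmonic function $u$. Approximating $u$ by polynomials with positive coefficients bounds every weight of every $f\in\mathcal K$.

**Oscillation.** On the primal or the Fourier side, depending on $\delta$, the zeros of these polynomials fill two arcs of the unit circle. We move a small fraction of the zeros away from a place near the end of an arc. This improves the bound, at the price of one oscillating term supported near weight $n/2$. So a near-optimal $f$ must correlate with that term.

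**Linearity.** For a linear code, we bound the correlation by repeated differencing. This gives exponential decay unless the end of the arc is at a dyadic multiple of $\pi$. In the dyadic case, the transform of the weight distribution is at most Gaussian near that frequency, up to fourth order. The oscillation is required slightly away from that frequency, where the Gaussian has already decayed.

## 4 A Priori Bounds for Delsarte's Program

Throughout, $z$ and $w$ are related by the involution $w=(1-z)/(1+z)$. It exchanges the unit circle and the imaginary axis, and it preserves $\Delta=\{|z|<1,\ \operatorname{Re}z>0\}$.

### 4.1 The potential

**Lemma 4.1.** *For each $\delta\in(0,1/2)$ there are $\gamma\in(0,\ln2)$, $\varphi_0\in(0,\pi/2]$ and continuous subharmonic functions $u,u^\perp:\mathbb C\to\mathbb R$ with*

$$u^\perp(w)=u(z)+\ln|1+w|-\gamma,\tag{1}$$

*such that the following hold for $U\in\{u,u^\perp\}$.*

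- **(i)** *$U(z)=U(-z)=U(\bar z)=U(1/z)+\ln|z|$ and $U(1)=0$. Thus $u^\perp(0)=-\gamma$ and $u(0)=-\gamma^\perp$, where $\gamma^\perp=\ln2-\gamma$.*
- **(ii)** *The Riesz measure of $u$ is a probability measure supported in $\{|z|=1,\ u(z)=0\}\cup\{|w|=1,\ u^\perp(w)=0\}$.*
- **(iii)** *$U(0)<U(z)\le U(|z|)$ for $z\ne0$, and $U(re^{i\varphi})$ is non-increasing in $\varphi\in[0,\pi/2]$. For each $r_2<1$ there is $c>0$ with $-\partial_\varphi U\ge cr\varphi$ for $0<r\le r_2$ and $0\le\varphi\le\pi/4$.*
- **(iv)** *$U(r)$ is convex in $\ln r$, strictly so on $(0,1)$. Also $U'(0^+)>0$ and $u'(1^-)=\delta$.*
- **(v)** *Let $v=u$ if $\delta\ge\delta_\pi$, and $v=u^\perp$ otherwise. Then $v(e^{i\varphi})=0$ for $|\varphi|\le\varphi_0$. On $\Delta$ we have $r\partial_rv=(1-\operatorname{Re}E)/2$, where $E$ is continuous on $\overline\Delta$. For some $C_0\ge1$, we have $0<E(e^{i\varphi})\le C_0\sqrt{\varphi_0-\varphi}$ whenever $0\le\varphi<\varphi_0$.*

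*Moreover, $\gamma$ is right-continuous in $\delta$, and $\varphi_0$ increases strictly to $\pi/2$ as $\delta\downarrow\delta_\pi$.*

*Proof.* Given $\varphi_0$, put $J_0=\cos^2\varphi_0$ and $J(z)=(z+1/z)^2/4$, and define

$$E(z)=\frac2\pi\int_0^1\arctan\sqrt{\frac{J(z)-J_0}{J_0+m^2/(1-m^2)}}\;dm\qquad(z\in\Delta).$$

The map $J$ takes $\Delta$ onto $\mathbb C\setminus(-\infty,1]$, and takes its upper half to the lower half-plane. So $E$ is holomorphic, $0<\operatorname{Re}E<1$, $E$ is real on $(0,1)$, and $\operatorname{Im}E<0$ when $\operatorname{Im}z>0$. The integrand has at worst logarithmic singularities, so $E$ extends continuously to $\partial\Delta\setminus\{0\}$.

The boundary value of $\operatorname{Re}\arctan\sqrt s$ is $0$ for $-1<s<0$ and $\pi/2$ for $s<-1$. Therefore:

- $E(e^{i\varphi})>0$ for $|\varphi|<\varphi_0$;
- $\operatorname{Re}E(e^{i\varphi})=0$ for $\varphi_0\le|\varphi|\le\pi/2$;
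- $\operatorname{Re}E(iy)=\frac{1-y^2}{1+y^2}=\operatorname{Re}\frac{1-iy}{1+iy}$ for $0<|y|\le1$.

By the last identity and reflection, $E$ extends holomorphically to a neighborhood of $0$, with $E(0)=1$.

On $\Delta$, let $v$ be the real part of a primitive of $(1-E)/(2z)$, normalized by $v(1)=0$. Then $r\partial_rv=(1-\operatorname{Re}E)/2$ and $\partial_\varphi v=(\operatorname{Im}E)/2$. Hence $v=0$ on the arc $|\varphi|\le\varphi_0$, and $v(iy)=v(0)+\ln|1+iy|$.

Extend $v$ to $\mathbb C$ by the symmetries in (i). Its normal derivative has a non-negative jump across the imaginary axis, and the jump $\operatorname{Re}E$ across the unit circle. So $v$ is subharmonic, with Riesz measure supported on the imaginary axis and the arcs $\{\pm e^{i\varphi}:|\varphi|\le\varphi_0\}$.

Set $v^\perp(w)=v(z)+\ln|1+w|-v(0)-\ln2$. This function is subharmonic, satisfies (i), and vanishes on the unit circle. Inside the disc, its Riesz measure is nonzero, symmetric, and supported on the imaginary axis. So there $v^\perp$ is a positive mixture of the functions
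$$\ln\left|\frac{w^2+s^2}{1+s^2w^2}\right|\qquad(0<s<1),$$
each of which decreases strictly in $\varphi\in[0,\pi/2]$.

Now put
$$\epsilon_0=E(1),\qquad\epsilon_1=v'(0^+)=\frac2\pi\int_0^1\sqrt{J_0+\frac{m^2}{1-m^2}}\,dm.$$
Differentiation gives $v'(1^-)=(1-\epsilon_0)/2$, $(v^\perp)'(1^-)=(1-\epsilon_1)/2$ and $(v^\perp)'(0^+)=\epsilon_0$. As $\varphi_0$ runs from $0$ to $\pi/2$, the quantity $\epsilon_0$ increases from $0$ to $2/\pi$, while $\epsilon_1$ decreases from $1$ to $2/\pi$.

If $\delta\ge\delta_\pi$, choose $\varphi_0$ with $\epsilon_0=1-2\delta$, and let $(u,u^\perp)=(v,v^\perp)$. Otherwise, choose it with $\epsilon_1=1-2\delta$, and let $(u,u^\perp)=(v^\perp,v)$. In both cases (1) holds with $\gamma=u(0)+\ln2$, and (ii) follows.

The harmonic function $-\partial_\varphi U$ is positive on the upper half of $\Delta$ and vanishes on $(0,1)$. Hopf's lemma gives $\partial_\varphi^2U(r)<0$ there, which is strict convexity in $\ln r$. Near $0$, the function $U-\ln|1+z|$ is constant on the imaginary axis. So $U|_\Delta$ extends harmonically near $0$, with $U'(0^+)>0$. These facts and compactness give the derivative bound in (iii). They also give $U(0)<0$, and hence $0<\gamma<\ln2$.

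On the support of its Riesz measure, $U-U(0)$ equals either $-U(0)$ or $\ln|1+z|$ with $z$ imaginary. The minimum principle then gives $U>U(0)$ away from $0$.

The bound in (v) follows from $\arctan s\le s$ if $\varphi_0<\pi/2$, and from $\arctan s\le\sqrt s$ if $\varphi_0=\pi/2$. Finally, $v(0)=-\int_0^1(1-E(r))\,dr/(2r)$ is continuous in $\varphi_0$. ∎

### 4.2 Bounding all weights

For a real polynomial $P=\sum p_jz^j$ of degree at most $n$, let
$$P^\perp(w)=e^{-\gamma n}(1+w)^nP(z)=\sum p_j^\perp w^j.$$
Given $f:\mathbb F_2^n\to\mathbb R$, let $a_j$ be $e^{\gamma^\perp n}$ times the average of $f$ over words of weight $j$. Let $b_j$ be the average of $\widehat f$ over these words. Parseval's identity for $f$ and $x\mapsto p_{|x|}/\binom n{|x|}$ reads

$$\sum_ja_jp_j=\sum_jb_jp_j^\perp.\tag{2}$$

Let $L(t)=\inf_{r>0}(u(r)-t\ln r)$, and define $L^\perp$ likewise from $u^\perp$. These functions are continuous on $[0,1]$, with $L(0)=-\gamma^\perp$ and $L^\perp(0)=-\gamma$. Put
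$$\|a\|=\max_j|a_j|e^{nL(j/n)},\qquad\|b\|=\max_j|b_j|e^{nL^\perp(j/n)}.$$

By (1), the bounds $|P|\le e^{n(u+\eta)}$ and $|P^\perp|\le e^{n(u^\perp+\eta)}$ on $\mathbb C$ are equivalent. By Cauchy's estimate and (iii), they imply

$$|p_j|\le e^{n(L(j/n)+\eta)},\qquad|p_j^\perp|\le e^{n(L^\perp(j/n)+\eta)}.\tag{3}$$

For $0<\rho<1$, let $f^\rho(x)=\rho^{|x|}f(x)$, with associated sequences $a^\rho$ and $b^\rho$. Then $a_j^\rho=\rho^ja_j$. Also, $\widehat{f^\rho}$ is the convolution of $\widehat f$ with independent $\mathrm{Bernoulli}(\frac{1-\rho}2)$ noise.

We use the following three results.

**(A)** (Bergweiler–Eremenko [BE15, Theorem 1].) Let a conjugation-invariant probability measure on $\mathbb C$ have a logarithmic potential $U$ with $U(z)\le U(|z|)$. Then it is a weak limit of normalized zero-counting measures of polynomials with positive coefficients.

**(B)** (Convergence of potentials; see the appendix of [BE15].) Let $U$ be subharmonic, with $U-\frac12\ln(1+|z|^2)$ continuous on the Riemann sphere. Suppose the normalized zero-counting measures of polynomials $G_k$ converge weakly to the Riesz measure of $U$. After scaling $G_k$ by constants, $\ln|G_k|/\deg G_k$ tends to $U$ in $L^1_{\rm loc}$ and is at most $U+o(1)$ uniformly on $\mathbb C$. The convergence is locally uniform on open sets free of zeros.

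**(C)** (The method of types.) Let $G$ be a fixed polynomial with all coefficients positive, and let $P$ be a power of $G$, of degree $n$. Then $p_j=e^{o(n)}\inf_{r>0}P(r)r^{-j}$, uniformly in $j$. This persists if $P$ is multiplied by one of finitely many fixed polynomials with all coefficients positive.

**Lemma 4.2.** *For $U\in\{u,u^\perp\}$ and $\eta>0$, there is a polynomial $G$ of some degree $m$, with all $m+1$ coefficients positive, such that $|G|\le e^{m(U+\eta)}$ on $\mathbb C$ and $G\ge e^{m(U-\eta)}$ on $[0,\infty)$.*

*Proof.* Results (A) and (B) give the upper bound, with $\eta/2$ in place of $\eta$. Since $G(r)=\max_{|z|\le r}|G(z)|$, they also give the lower bound on any prescribed compact subinterval of $(0,\infty)$.

Pass to a power of $G$ to make $m$ large, and add $e^{mU(0)}(1+z+\dots+z^m)$. By (i) and (iii), we have $U\ge U(0)+\max(0,\ln|z|)$, so the upper bound survives. The two sides of this inequality differ by $o(1)$ near $0$ and near $\infty$, so the lower bound now holds there too. ∎

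**Lemma 4.3.** *If $f\ge0$ and $\widehat f\ge0$, then $\|a\|=e^{o(n)}\|b\|$. If $f\in\mathcal K$ and $f(0)=1$, then $\|a\|,\|b\|\le e^{o(n)}$.*

*Proof.* Take $G$ from Lemma 4.2 for $u$, and let $P=G^N(1+z)^{n-mN}$ with $N=\lfloor n/m\rfloor$. By (C), (2) and (3),
$$e^{-(\eta+o(1))n}\|a\|\le\sum a_jp_j=\sum b_jp_j^\perp\le e^{(\eta+o(1))n}\|b\|.$$
The reverse inequality is symmetric, and $\eta$ is arbitrary. This proves the first claim.

For the second, take $G$ for $u^\perp$, and define $P$ by $P^\perp=G^N(1+w)^{n-mN}$. Let $P_\rho(z)=P(\rho z)$. Then
$$P_\rho^\perp(w)=\Big(\tfrac{(1+\rho)+(1-\rho)w}2\Big)^nP^\perp\Big(\tfrac{(1-\rho)+(1+\rho)w}{(1+\rho)+(1-\rho)w}\Big),$$
so (C) applies to $P_\rho^\perp$.

For $w\ge0$ we have $z\in[-1,1]$, and then $u(\rho z)-u(z)\ge u(\rho)$ by evenness and convexity. Hence $P_\rho^\perp(w)\ge e^{n(u^\perp(w)+u(\rho)-\eta-o(1))}$ for $w\ge 0$. Apply (2) to $P_\rho$, use the first claim, and let $\eta\to0$. This gives
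$$e^{n(u(\rho)-o(1))}\|a\|\le\|a^\rho\|\le\max\{1,\ \rho^{\delta n}\|a\|\}.$$
By (iv), $u(\rho)>\delta\ln\rho$, so the maximum equals $1$ for large $n$. Now let $\rho\to1$. ∎

**Corollary 4.4.** *There is $y_0\in(0,1)$ such that every $f\in\mathcal K$ satisfies*
$$\sum_xf(x)\le\sum_d\widehat f(d)y_0^{|d|}\le e^{(\gamma+o(1))n}f(0),\qquad\sum_xf(x)y_0^{|x|}\le e^{o(n)}f(0).$$
*If $\delta\le1/4$, the first chain of inequalities also holds with $1/12$ in place of $y_0$.*

*Proof.* By (iii) and (iv), a small $y_0$ satisfies $U(r)\ge U(0)+\ln(1+y_0r)$ on $[0,1]$. By (i), this extends to all $r\ge0$. Hence $\binom njy_0^j\le e^{n(L^\perp(j/n)+\gamma)}$, and likewise with $L$ and $\gamma^\perp$. Now apply Lemma 4.3.

If $\delta\le1/4$, then $u(z)\ge\delta\ln z$ on $(0,1)$ gives
$$u^\perp(r)+\gamma\ge(1-\delta)\ln(1+r)+\delta\ln(1-r)\ge r/3\qquad(r\le1/4).$$
By monotonicity, $u^\perp(r)+\gamma\ge r/12$ on $[0,1]$. ∎

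**Proposition 4.5** (Salmon). *We have $R_D(\delta)=\gamma/\ln2$. The rate is the same if only nonzero weights in $[\delta n,(1-\delta)n]$ are allowed.*

*Proof.* Corollary 4.4 gives the upper bound. For the lower bound, take a radial dual solution $g$ of the two-sided program, of value $V$, and rescale it so that $\sum|g|=1$. Let $P(z)=\sum g(x)z^{|x|}$. Then $|P|\le1$ for $|z|=1$, and $|(1+w)^nP(z)|\le2^ng(0)\le V$ for $|w|=1$.

Fix $\delta'>\delta$, with associated $u_{\delta'}$ and $\gamma_{\delta'}$, and suppose $V\le e^{\gamma_{\delta'}n}$. By (ii) and the maximum principle, $|P|\le e^{nu_{\delta'}}$ everywhere. Apply Cauchy's estimate at radii $r$ and $1/r$, with $r<1$ close to $1$. It shows that $|g|$ has mass $o(1)$ on the weights outside $[\delta n,(1-\delta)n]$.

But $\sum g>0$, and $g\le0$ inside that range, so this mass exceeds $1/2$. Hence $V>e^{\gamma_{\delta'}n}$ for large $n$. Let $\delta'\downarrow\delta$. ∎

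## 5 Near-optimal Solutions Oscillate

Let $S(x)=n-2|x|$. For $\zeta=\lambda+i\theta$, define
$$\Phi_f(\zeta)=\frac1{\cosh^n\lambda}\cdot\begin{cases}e^{-\gamma n}\sum_xf(x)e^{\zeta S(x)}&\text{if }\delta\ge\delta_\pi,\\[2pt]2^{-n}\sum_x\widehat f(x)e^{\zeta S(x)}&\text{if }\delta<\delta_\pi.\end{cases}$$
With $\theta_0=\varphi_0/2$ and $C_1=10C_0$, let
$$\mathcal B_y=\{\lambda+i\theta\ :\ |\lambda|\le C_1\sqrt y,\ \ \theta_0-2y\le|\theta|\le\theta_0-y\}.$$

**Theorem 5.1.** *For every sufficiently small $y>0$ and every $\eta_1>0$, there is $\eta_2>0$ with the following property. For large $n$, there is a complex measure $\nu$ on $\mathcal B_y$, of total variation at most $e^{\eta_1n}$, such that $\mathsf o(f)=\int\Phi_f\,d\nu$ is a real linear functional and*
$$e^{-\gamma n}\sum_xf(x)\le\mathsf o(f)+e^{-\eta_2n}f(0)\qquad\text{for all }f\in\mathcal K.$$

For a sequence $c$, write
$$H_c(t,\varphi)=\sum_jc_j\binom njt^j(1-t)^{n-j}e^{-ij\varphi}.$$
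Let $a^*$ be the sequence on the side of $v$. That is, $a^*=a$ if $v=u$, and $a^*=b$ otherwise. Then

$$H_{a^*}(t,\varphi)=e^{-in\varphi/2}\,\Phi_f(\lambda+i\varphi/2)\qquad\text{when }\tanh\lambda=1-2t.\tag{4}$$

By (2), $H_a(t,0)=e^{-\gamma n}\sum\widehat f(d)(1-2t)^{|d|}$ and $H_b(t,0)=\sum f(x)(1-2t)^{|x|}$. So Corollary 4.4 gives, for $f\in\mathcal K$,

$$H_a(t,0),\ H_b(t,0)\le e^{o(n)}f(0)\qquad\text{when }|1-2t|\le y_0.\tag{5}$$

### 5.1 Perturbing the potential

Put $\beta=3C_0\sqrt y$ and $I=[\varphi_0-\frac72y,\ \varphi_0-\frac52y]$. Take $y$ so small that $4y<\varphi_0$, $3\beta<\min(y_0,E(1))$ and $\operatorname{artanh}3\beta<C_1\sqrt y$.

In the plane of $v$, let $Q=\{re^{i\varphi}:|\ln r|\le s_0,\ |\varphi|\in I\}$. By (i) and (v), we can choose $s_0\in(0,1/2)$ such that

$$v(re^{i\varphi})\le\tfrac12\ln r+\tfrac\beta2|\ln r|\qquad\text{on }Q.\tag{6}$$

Let $\Omega$ be the union of $\Delta$ and two small conjugate open discs, centered on the unit circle, with closures in the interior of $Q$. We view $\Omega$, and functions on it, in either coordinate $z$ or $w$. Take the discs so small that $\Omega$ misses $\{|w|<1,\ |\arg w|\ge3\pi/4\}$.

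Replace $u$ inside $\Omega$ by the harmonic function with the same boundary values, and call the result $u+h$. The function $h$ is continuous, conjugation-invariant, harmonic on $\Delta$, and zero off $\Omega$. It is positive on $\Omega$, because $u$ is not harmonic there. The function $u+\eta h$ is subharmonic for $0\le\eta\le1$.

Reflection across $\partial\Delta$ and Hopf's lemma give constants $c_1,C>0$ with these properties:

- $h\ge c_1\sigma$ at $z=e^{-\sigma}$, for small $\sigma>0$;
- $h\le C|w|$ everywhere;
- $h\le C|\ln r|$ on $\partial Q$.

In the plane of $U\in\{u,u^\perp\}$, let $h^*(r)$ be the maximum of $h$ on the circle of radius $r$, omitting the part inside $Q$ when $U=v$. Then $h^*(r)=0$ for $r\ge1$, and $h^*(r)\to0$ as $r\uparrow1$.

Let $q=u^\perp(w)+\gamma=u(z)-\ln|(1+z)/2|$. By (iii), $q\ge0$ and $c_2:=\min_{|w|\ge1/2}q>0$. Choose $r_1\in(0,1/4)$ such that, in the $w$-plane, $h^*(r)\le c_1c_2/8$ for $r\ge1-r_1$. Let $t_1$ be the value of $r\partial_ru^\perp$ at $r=1-r_1$.

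For small $\eta>0$, put $\kappa=c_1\eta/4$ and define
$$\psi=u+\eta h-\kappa(q+\eta h),\qquad\psi^\perp=u^\perp+\eta h-\kappa(q+\eta h).$$
Equivalently,
$$\psi=(1-\kappa)(u+\eta h)+\kappa\ln\left|\tfrac{1+z}2\right|,\qquad\psi^\perp=(1-\kappa)(u^\perp+\eta h)-\kappa\gamma.$$
At $z=\rho=e^{-\sigma}$ we have $u\ge-\delta\sigma$ and $q\le\sigma$. So for small $\eta$ and $\sigma$,

$$\psi(\rho)\ge-\delta\sigma+c_1\eta\sigma/2.\tag{7}$$

Let $n'$ be the largest even integer that is at most $(1-\kappa)n$. Choose a real polynomial $G_n$ of degree $n'$ whose zeros lie on the support of the Riesz measure of $u+\eta h$ and equidistribute to that measure. Normalize $G_n$ as in (B), with $G_n>0$ on $(0,1)$. Set
$$P=G_n\cdot\big(\tfrac{1+z}2\big)^{n-n'}.$$
Then $\frac1n\ln|P|\le\psi+o(1)$ uniformly, and $\frac1n\ln|P|\to\psi$ locally uniformly on $\Delta$. The same holds for $P^\perp$ and $\psi^\perp$.

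### 5.2 Coefficient estimates

Write $t=j/n$. An index $j$ is *central* if it is on the side of $v$ and $|1-2t|<2\beta$.

**Lemma 5.2.** *For sufficiently small $\eta$, the following hold.*

- **(a)** *For non-central $j$ with $t\ge\delta$, we have $|p_j|\le e^{n(L(t)+o(1))}$.*
- **(b)** *For non-central $j$ with $t\ge t_1$, we have $|p_j^\perp|\le e^{n(L^\perp(t)-\kappa c_2/2+o(1))}$.*
- **(c)** *The function $\tau(r)=r\partial_r\psi^\perp(r)$ increases on $(0,1-r_1/2]$ from $0$ to a value above $t_1$. For each $t_0>0$, uniformly for $t=\tau(r)\in[t_0,t_1]$,*
$$p_j^\perp=e^{n(\psi^\perp(r)-t\ln r+o(1))}>0.$$

*Proof.* Let $U$ be the potential on the side in question, and let $L_U$ be the corresponding function $L$ or $L^\perp$. Let $r_t$ minimize $U(r)-t\ln r$; for $t=1$, let $r_t\to\infty$. We claim that there is a contour around the origin, of bounded length in the metric $|dz/z|$, on which

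$$U+\eta h-t\ln r\le L_U(t)+\eta h^*(r_t).\tag{8}$$

By (iii), the circle of radius $r_t$ works, unless $U=v$ and the circle meets $Q$. In that case, replace its arcs in $Q$ by detours along $\partial Q$. The detours go inward if $t<1/2$ and outward if $t>1/2$.

On a detour, $|\ln r|\ge|\ln r_t|$, and (6) gives
$$v-t\ln r\le-\tfrac12\big(|1-2t|-\beta\big)|\ln r|.$$
Convexity gives $v(r_t)\ge\frac12\ln r_t+\frac12E(1)|\ln r_t|$. Since $E(1)\ge2\beta$ and $|1-2t|\ge2\beta$, it follows that
$$L_v(t)\ge-\tfrac12\big(|1-2t|-2\beta\big)|\ln r|.$$
Thus $v-t\ln r\le L_v(t)-\frac\beta2|\ln r|$ on the detour. This absorbs $\eta h$ once $C\eta\le\beta/2$, which proves (8).

In case (a), $r_t\ge1$ and $\psi\le u+\eta h$. In case (b), $r_t\ge1-r_1$, so $\eta h^*(r_t)\le\kappa c_2/2$, and $q\ge c_2$ on the contour. Cauchy's formula gives both bounds.

For (c), we claim that for $0<r\le1-r_1/2$,

$$\psi^\perp(re^{i\varphi})<\psi^\perp(r)\quad(0<|\varphi|\le\pi),\qquad\partial_\varphi^2\psi^\perp(r)<0.\tag{9}$$

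It suffices to check this for $u^\perp+\eta h$ and $\varphi\ge0$.

- For $\varphi\le\pi/4$, we have $-\partial_\varphi u^\perp\ge cr\varphi$. Also $|\partial_\varphi h|=O(r\varphi)$, since $h|_\Delta$ is even in $\varphi$ and extends harmonically near $w=0$.
- For $\pi/4\le\varphi\le3\pi/4$, we have $u^\perp(r)-u^\perp(re^{i\varphi})\ge c'r$ by (i) and (iii), while $h\le Cr$.
- For $\varphi\ge3\pi/4$, we have $h(re^{i\varphi})=0<h(r)$ and $u^\perp(re^{i\varphi})\le u^\perp(r)$.

The constants do not depend on $\eta$, so (9) holds for small $\eta$. By harmonicity, $\tau$ is increasing. Strict convexity of $u^\perp$ gives $\tau(1-r_1/2)>t_1$ for small $\eta$.

On $\Delta$, write $P^\perp=e^{nF_n}$ with $F_n$ real on $(0,1)$. The functions $F_n$ converge locally uniformly, together with their derivatives. Apply Cauchy's formula on the circle whose radius solves $rF_n'(r)=t$. By (9), angles outside any fixed neighborhood of $0$ contribute an exponentially small fraction of $P^\perp(r)r^{-j}$. Near $0$, the integrand is
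$$P^\perp(r)r^{-j}\exp\big(-nV\varphi^2/2+O(n|\varphi|^3)\big),$$
with $V$ bounded above and away from zero. Laplace's method gives (c). ∎

### 5.3 Proof of Theorem 5.1

We choose $\eta$, then $\sigma$, then $t_0$, each sufficiently small, and then let $n\to\infty$. Put $\rho=e^{-\sigma}$. Let $f\in\mathcal K$ with $f(0)=1$. By Lemma 4.3, $\|a^\rho\|,\|b^\rho\|\le e^{o(n)}$.

Call a quantity *negligible* if its absolute value is at most $e^{(-\delta\sigma+o(1))n}$. Any bound $e^{-cn}$, with $c>0$ independent of $\sigma$, is negligible.

Define the window
$$\omega_j=(n+1)\binom nj\int_{|1-2t|\le3\beta}t^j(1-t)^{n-j}\,dt.$$
This is the probability that a $\mathrm{Beta}(j+1,n-j+1)$ variable lies in the range of integration. So $0\le\omega_j\le1$, and $1-\omega_j\le e^{-c_3n}$ for central $j$, where $c_3=c_3(\beta)>0$.

Consider the identity $\sum a_j^\rho p_j=\sum b_j^\rho p_j^\perp$. On the side of $v$, split each term into its multiples by $\omega_j$ and by $1-\omega_j$. Let $P^*$ be the polynomial on that side. We estimate all the pieces.

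**1. The multiples of $\omega_j$.** Their sum is
$$\frac{n+1}{2\pi}\int_{-\pi}^{\pi}\int_{|1-2t|\le3\beta}P^*(e^{i\varphi})\,H_{a^{*\rho}}(t,\varphi)\,dt\,d\varphi.$$
Let $W(f)$ be the part of this integral with $|\varphi|\in I$. It is real, by conjugation symmetry.

For the remaining $\varphi$, we have $h=0$ and $v\le0$ at $e^{i\varphi}$. If $v=u$, then $|P^*|\le e^{o(n)}$ there, and (5) gives $|H_{a^\rho}|\le e^{o(n)}(1-t+t\rho)^n$. This is negligible, because $t\ge(1-3\beta)/2>\delta$. If $v=u^\perp$, then $|P^*|\le e^{(-\kappa c_2+o(1))n}$ there, and $|H_{b^\rho}|\le e^{o(n)}$ by (5) applied to $f^\rho\in\mathcal K$. This is also negligible.

**2. Central multiples of $1-\omega_j$.** Here $L_v(j/n)=0$, so $a_j^{*\rho}\le e^{o(n)}$. Cauchy's estimate on the unit circle bounds the coefficient of $P^*$ by $e^{(\eta\max h+o(1))n}$. These terms are negligible once $\eta\max h\le c_3/2$.

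**3. The remaining terms on the left.** At $j=0$ we have $\psi(0)=u(0)-\kappa\gamma$, so the term is at most $e^{(-\kappa\gamma+o(1))n}$ in absolute value. The terms with $0<j<\delta n$ vanish. Those with $j\ge\delta n$ are at most $\rho^{\delta n}e^{o(n)}$ in absolute value, by Lemma 5.2(a). All are negligible.

**4. The remaining terms on the right with $j\ge t_1n$.** These are negligible by Lemma 5.2(b).

**5. The terms on the right with $j\le t_0n$.** By (5),
$$b_j^\rho\le\sum_xf(x)\rho^{|x|}=e^{\gamma n}\big(\tfrac{1+\rho}2\big)^nH_a\big(\tfrac\rho{1+\rho},0\big)\le e^{(\gamma+o(1))n}\big(\tfrac{1+\rho}2\big)^n.$$
We have $(1+\rho)/2<e^{-\delta\sigma}$ and $\psi^\perp(0)=-\gamma$. Cauchy's estimate on a small circle therefore makes these terms negligible, provided $t_0$ is small enough.

**6. The terms on the right with $t_0n<j<t_1n$.** These are non-negative by Lemma 5.2(c). Put $w_\rho=(1-\rho)/(1+\rho)$, and arrange that $t_0<\tau(w_\rho)<t_1$. Take $j=\lfloor\tau(w_\rho)n\rfloor$. This index lies outside the window, so its factor $1-\omega_j$, if present, is at least $1/2$.

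The convolution formula for $\widehat{f^\rho}$ gives $b_j^\rho\ge\widehat f(0)\big(\frac{1+\rho}2\big)^nw_\rho^j$. By Lemma 5.2(c), this one term is at least $\Pi_n\,e^{-\gamma n}\sum f$, where $\Pi_n=e^{n(\psi(\rho)+o(1))}$ does not depend on $f$.

Together, these estimates give
$$\Pi_n\,e^{-\gamma n}\sum_xf(x)\le\pm W(f)+e^{(-\delta\sigma+o(1))n},$$
where the sign depends only on the side of $v$. Set $\mathsf o=\pm W/\Pi_n$. By (7), the claimed inequality holds with $\eta_2=c_1\eta\sigma/4$.

It remains to express $\mathsf o$ through a measure on $\mathcal B_y$. The quantity $H_{a^*}(t,\varphi)$ is a homogeneous form of degree $n$, evaluated at $(1-t,\ te^{-i\varphi})$. Passing from $f$ to $f^\rho$ composes this form with a linear map within $O(\sigma)$ of the identity. Hence $H_{a^{*\rho}}(t,\varphi)$ equals $H_{a^*}(t',\varphi')$ times a factor of modulus $e^{O(\sigma)n}$. Both this factor and the point $(t',\varphi')=(t,\varphi)+O(\sigma)$ are independent of $f$.

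By (4), for small $\sigma$ the functional $\mathsf o$ is therefore an integral of $\Phi_f$ over $\mathcal B_y$. The total variation of the measure is at most $e^{(\eta\max h+O(\sigma)+o(1))n}\le e^{\eta_1n}$. ∎

## 6 Linear Distributions Do Not Oscillate

A probability distribution on $\mathbb F_2^n$ is *$m$-linear* if it is the law of a row of a random $m\times n$ matrix whose law is $\mathrm{GL}_m(\mathbb F_2)$-invariant.

**Theorem 6.1.** *Let $\alpha,\lambda_0>0$. For infinitely many $n$, let $\mu_n$ be $m$-linear for some $m\ge\alpha n$, and let $Z_n(\zeta)=\mathbb E_{\mu_n}e^{\zeta S}$. Suppose that $Z_n(\lambda)\le e^{o(n)}\cosh^n\lambda$, uniformly for real $|\lambda|\le\lambda_0$. Then for every sufficiently small $y>0$ there is $c>0$ such that, for large $n$,*
$$|Z_n(\zeta)|\le e^{-cn}\cosh^n(\operatorname{Re}\zeta)\qquad(\zeta\in\mathcal B_y).$$

*Proof.* Let $D$ be the row span of the random matrix, and let $Z_D(\zeta)=\mathbb E_{x\in D}e^{\zeta S(x)}$. A uniformly random combination of the rows is uniform on $D$. So

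$$\mathbb E_DZ_D(\zeta)=(1-2^{-m})Z_n(\zeta)+2^{-m}e^{\zeta n}.\tag{10}$$

For $|\operatorname{Re}\zeta|$ small, $Z_n$ and $\mathbb E_DZ_D$ therefore differ by at most $e^{-\alpha n/4}$.

Fix $y_1\in(0,\tanh\lambda_0]$ with $1+y_1\le2^\alpha$, and put
$$N=\sum_{d\in D^\perp}y_1^{|d|}=\mathbb E_{x\in D}\prod_i\big(1+y_1(-1)^{x_i}\big)\ge1.$$
By (10) and the hypothesis, $\mathbb E_DN\le e^{o(n)}$.

For $A\subseteq[n]$, keep only the dual words supported in $A$, and then only the codewords vanishing on $A$. This gives

$$\Pr_{x\in D}[x|_A=0]\le N(1+y_1)^{-|A|}.\tag{11}$$

Applying Cauchy–Schwarz $s$ times gives the Gowers inequality

$$|Z_D(\zeta)|^{2^s}\le\mathop{\mathbb E}_{x,h^1,\dots,h^s\in D}\ \prod_{\omega\in\{0,1\}^s}\exp\Big(\zeta_\omega\,S\big(x+\textstyle\sum_k\omega_kh^k\big)\Big).\tag{12}$$

Here $\zeta_\omega=\zeta$ for even $|\omega|$, and $\zeta_\omega=\bar\zeta$ for odd $|\omega|$. For $\zeta=i\theta$, the product equals

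$$\exp\Big(i2^s\theta\sum_{k\in T}(-1)^{x_k}\Big),\qquad\text{where }T=\operatorname{supp}h^1\cap\dots\cap\operatorname{supp}h^s.\tag{13}$$

By conjugation, it suffices to treat the part of $\mathcal B_y$ near $i\theta_0$.

**Case 1: $\theta_0/\pi$ is not a dyadic rational.** Choose $s\ge1$ with $(1+y_1)^{-s}\le y_1$. For $\theta$ near $\theta_0$, both $|\cos2^s\theta|$ and $|\sin2^s\theta|$ are at most some $\vartheta<1$.

Let $N_T$ be the number of words of $D^\perp$ supported in $T$. Expand (13) in characters. Its average over $x$ has modulus at most
$$\min\big(1,\ \vartheta^{|T|}N_T\big)\le\big(\vartheta^{|T|}N_T\big)^{1/2}.$$

A uniform word of $D$ is all ones on $A$ with probability at most $\Pr[x|_A=0]$. So (11) gives
$$\mathbb EN_T\le\sum_{d\in D^\perp}N^s(1+y_1)^{-s|d|}\le N^{s+1}.$$

On an information set of $D$, the events $k\in T$ are independent, each with probability $2^{-s}$. Using (11) with $A=[n]$, we obtain
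$$\mathbb E\,\vartheta^{|T|}\le\big(1-2^{-s}(1-\vartheta)\big)^{\dim D}\le Ne^{-c'n}$$
for a constant $c'>0$.

By (12) and Cauchy–Schwarz, $|Z_D(i\theta)|^{2^{s+1}}\le N^{s+2}e^{-c'n}$. Since $s+2\le2^{s+1}$, averaging over $D$ gives $|Z_n(i\theta)|\le e^{-c''n}$ on a fixed interval around $\theta_0$, with $c''>0$.

The function $\frac1n\ln|Z_n(\zeta)|-|\operatorname{Re}\zeta|$ is non-positive, and it is subharmonic on each side of the imaginary axis. By the two-constants theorem, $|Z_n|\le e^{-c''n/4}$ on a fixed neighborhood of $i\theta_0$. This proves the claim in Case 1.

**Case 2: $2^s\theta_0\in2\pi\mathbb Z$ for some $s\ge1$.** Write $\zeta=i\theta_0+\xi$. By (13), the term $i\theta_0$ drops out of (12). The remaining product is $\prod_k\Psi(x_k,h^1_k,\dots,h^s_k)$, where
$$\Psi(e_0,e)=\exp\Big(\sum_\omega\xi_\omega(-1)^{e_0+\omega\cdot e}\Big)\qquad\text{on }\mathbb F_2^{s+1}.$$

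The characters in the exponent are distinct, and terms of odd order in $\xi$ vanish on averaging over $e_0$. Hence
$$\mathbb E\Psi=1+2^{s-1}\operatorname{Re}\xi^2+O(|\xi|^4).$$
Every other coefficient in the character expansion of $\Psi$ is $O(|\xi|)$. For small $\xi$, each is therefore at most $y_1^{s+1}|\mathbb E\Psi|$ in modulus.

Poisson summation over $D^{s+1}$ now bounds the right side of (12) by $|\mathbb E\Psi|^nN^{s+1}$. Take $2^s$-th roots, use $s+1\le2^s$, and average over $D$. For all sufficiently small $\xi$, this gives
$$V_n(\xi):=\tfrac1n\ln|Z_n(i\theta_0+\xi)|-\ln|\cosh\xi|\le C|\xi|^4+o(1).$$

For real $\xi$, the hypothesis gives the better bound $V_n(\xi)\le o(1)$. Apply the two-constants theorem to the subharmonic function $V_n$ on the lower half-disc of radius $\varrho=4C_1\sqrt y$. The points of $\mathcal B_y$ under consideration have $|\xi|\le\varrho/2$ and $-2y\le\operatorname{Im}\xi\le-y$. From such a point, the semicircle has harmonic measure $O(y/\varrho)$. Thus
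$$V_n(\xi)\le O(\varrho^3y)+o(1)=O(y^{5/2})+o(1).$$

On the other hand, $|\cosh\xi|^2=\cosh^2(\operatorname{Re}\xi)-\sin^2(\operatorname{Im}\xi)$. So for small $y$,
$$\ln|\cosh\xi|\le\ln\cosh(\operatorname{Re}\xi)-y^2/4.$$
The claim follows with $c=y^2/5$. ∎

## 7 Dual Solutions Beyond the Delsarte Rate

By strong LP duality, it suffices in both theorems below to bound the primal optimum.

### 7.1 All distances

**Theorem 7.1.** *For every $\delta\in(0,1/2)$ and $\alpha>0$ there is $c>0$ such that, for all large $n$ and all $\ell\ge\alpha n$, level $\ell$ of the hierarchy has a dual feasible solution of value at most $2^{\ell n(R_D(\delta)-c)}$.*

*Proof.* Suppose not. By Proposition 4.5, along a sequence of lengths $n$ there are levels $\ell\ge\alpha n$ and $\mathrm{GL}_\ell(\mathbb F_2)$-invariant primal solutions $F$ of value at least $e^{(\gamma-o(1))\ell n}$. Define $V_0=1$ and
$$V_j=\sum_{X_1,\dots,X_j}F(X_1,\dots,X_j,0,\dots,0),$$
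$$f_j(x)=\frac1{V_{j-1}}\sum_{X_1,\dots,X_{j-1}}F(X_1,\dots,X_{j-1},x,0,\dots,0).$$
Then $f_j(0)=1$ and $\sum f_j=V_j/V_{j-1}$. Moreover, $\widehat{f_j}(d)$ is a positive constant times
$$\sum_{A_{j+1},\dots,A_\ell}\widehat F(0,\dots,0,d,A_{j+1},\dots,A_\ell).$$
So $f_j\in\mathcal K$. After normalization, $f_j$ is $j$-linear and $\widehat{f_j}$ is $(\ell-j+1)$-linear.

By Corollary 4.4, every ratio $V_j/V_{j-1}$ is at most $e^{(\gamma+o(1))n}$. Their product is $V_\ell\ge e^{(\gamma-o(1))\ell n}$. Hence some $j\in[\ell/3,2\ell/3]$ has $\sum f_j=e^{(\gamma+o(1))n}$. Put $f=f_j$.

Let $\mu_n$ be the normalization of $f$ if $\delta\ge\delta_\pi$, and of $\widehat f$ otherwise. Then $\Phi_f(\zeta)=e^{o(n)}Z_n(\zeta)/\cosh^n(\operatorname{Re}\zeta)$, where the factor $e^{o(n)}$ does not depend on $\zeta$. By (4) and (5), Theorem 6.1 applies with $\alpha/3$ in place of $\alpha$. It gives a small $y$ and a constant $c'>0$ with $|\Phi_f|\le e^{-c'n}$ on $\mathcal B_y$.

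Theorem 5.1 with $\eta_1=c'/2$ now gives $e^{-o(n)}\le e^{-c'n/2}+e^{-\eta_2n}$, a contradiction. ∎

**Corollary 7.2.** *For every $\delta\in(0,1/2)$ there is $c>0$ such that, for large $n$, every binary linear code of length $n$ and distance at least $\delta n$ has at most $2^{(R_D(\delta)-c)n}$ words. In particular, this holds for $(1-2\delta)$-balanced linear codes.*

*Proof.* Apply Theorem 7.1 with $\ell=n$ to the primal solution $\mathbf 1_{C^\ell}$. ∎

### 7.2 Constant levels

**Theorem 7.3.** *There is $\delta_1>\delta_\pi$ with the following property. For every $\delta\in(\delta_\pi,\delta_1)$ there are constants $\ell$ and $c>0$ such that, for large $n$, level $\ell$ of the partial Fourier hierarchy has a dual feasible solution of value at most $2^{\ell n(R_D(\delta)-c)}$.*

*Proof.* Choose $\delta_1\le1/4$ so that $0<\cot\varphi_0<1/12$ throughout $(\delta_\pi,\delta_1)$. Let $F$ be a $\mathrm{GL}_\ell(\mathbb F_2)$-invariant primal solution, with $\ell$ a constant to be chosen.

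By Farkas' lemma, the dual cone $\mathcal K^*$ is generated by evaluations of $f$, evaluations of $\widehat f$, and signed evaluations of $f$ at forbidden weights. The partial Fourier constraints therefore give

$$(\mathsf q_1\otimes\dots\otimes\mathsf q_\ell)F\ge0\qquad\text{for all }\mathsf q_1,\dots,\mathsf q_\ell\in\mathcal K^*.\tag{14}$$

Let $\mathsf d(f)=f(0)$ and $\mathsf m(f)=e^{-\gamma n}\sum f$. For $0\le j\le\ell-2$, let $F_j(x,x')$ be the result of applying $\mathsf m^{\otimes j}\otimes\mathsf d^{\otimes(\ell-2-j)}$ to the last $\ell-2$ rows of $F$. This function is $\mathrm{GL}_2(\mathbb F_2)$-invariant. By Corollary 4.4 and (14), $F_j(0,0)\le e^{o(n)}$. The functions $f_h=F_j(\cdot,h)$ and $f=F_j(0,\cdot)$ lie in $\mathcal K$, and $f_h(0)=f(h)$.

*Step 1: two rows cannot oscillate together.* Let $\zeta,\zeta'\in\mathcal B_y$. Since $F_j(x,x+h)=f_h(x)$, we have
$$\Sigma:=\sum_{x,x'}F_j(x,x')e^{\zeta S(x)+\zeta'S(x')}=\sum_h\sum_xf_h(x)\prod_ke^{\xi_k(-1)^{x_k}},$$
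where $\xi_k=\zeta+(-1)^{h_k}\zeta'$.

Up to $O(\sqrt y)$, the number $\xi_k$ is $\pm i\varphi_0$ on a set $T$ and $0$ off $T$. Depending only on the signs of $\operatorname{Im}\zeta$ and $\operatorname{Im}\zeta'$, the set $T$ is either $\operatorname{supp}h$ or its complement.

Expand each factor as $\cosh\xi_k+(-1)^{x_k}\sinh\xi_k$, and use $\cot\varphi_0<1/12$. For small $y$, the sum over $x$ has modulus at most
$$e^{O(\sqrt y)n}(\sin\varphi_0)^{|T|}\sum_d\widehat{f_h}(\mathbf 1_T+d)\,12^{-|d|}.$$
Since $f_h\ge0$, removing the shift $\mathbf 1_T$ can only increase the last sum. So that sum is at most $e^{(\gamma+o(1))n}f(h)$, by Corollary 4.4.

Since $\widehat f\ge0$, we also have $\sum_hf(h)r^{n-|h|}\le\sum_hf(h)r^{|h|}$ for $0<r<1$. For either choice of $T$, we conclude that
$$|\Sigma|\le e^{(\gamma+O(\sqrt y)+o(1))n}\Big(1+(\sin\varphi_0)^{\delta n}e^{\gamma n}\Big).$$
As $\sin\varphi_0<1$, we can fix $y$ and $c'>0$, independently of $\ell$, such that $e^{-2\gamma n}|\Sigma|\le e^{-c'n}$ for large $n$.

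Take $\mathsf o$ and $\eta_2$ from Theorem 5.1, with this $y$ and $\eta_1=c'/3$. Then $|(\mathsf o\otimes\mathsf o)F_j|\le e^{-c'n/3}$.

*Step 2: iteration.* Put $\mathsf p=\mathsf o+e^{-\eta_2n}\mathsf d$. By Theorem 5.1, both $\mathsf p-\mathsf m$ and $\mathsf p$ lie in $\mathcal K^*$. Let
$$\Lambda_j=\big(\mathsf p\otimes\mathsf m^{\otimes j}\otimes\mathsf d^{\otimes(\ell-1-j)}\big)F.$$
We have the identity
$$\mathsf p\otimes\mathsf p=\mathsf o\otimes\mathsf o+e^{-\eta_2n}(\mathsf p\otimes\mathsf d+\mathsf d\otimes\mathsf p)-e^{-2\eta_2n}\,\mathsf d\otimes\mathsf d.$$
Together with (14) and the symmetry of $F$, it gives
$$\Lambda_{j+1}\le(\mathsf p\otimes\mathsf p)F_j\le e^{-c'n/3}+2e^{-\eta_2n}\Lambda_j.$$

By (4) and (5), $\Lambda_0\le e^{(\eta_1+o(1))n}$. So for any constant $\ell>1+\eta_1/\eta_2$, the quantity $\Lambda_{\ell-1}$ is exponentially small. Finally, (14) gives
$$e^{-\gamma\ell n}\sum_XF(X)=\mathsf m^{\otimes\ell}F\le\Lambda_{\ell-1}.$$
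Proposition 4.5 completes the proof. ∎

## 8 Conclusion

Delsarte's program is not asymptotically tight for binary linear codes at any relative distance in $(0,1/2)$, and the higher-order LPs detect this. In particular, lifted level 1 solutions can be improved exponentially, which answers a question of [CJJLL25]. Several questions remain.

- Does some constant level beat $R_D(\delta)$ for every $\delta$? Our general argument needs a linear level to make the last term of (10) exponentially small.
- How large is $R_D(\delta)-R_{\rm Lin}(\delta)$? Is it a constant fraction of $R_D(\delta)$ as $\delta\to1/2$?
- Theorem 5.1 applies to the distance distribution of any code. Can the oscillation be ruled out without linearity?

## Appendix A: Notation

We write $|x|$ for Hamming weight and $[n]=\{1,\dots,n\}$. Fourier transforms are unnormalized: $\widehat f(d)=\sum_xf(x)(-1)^{d\cdot x}$, and likewise for functions of matrices. A linear code is *$\epsilon$-balanced* if all its nonzero weights lie in $[(1-\epsilon)n/2,\ (1+\epsilon)n/2]$.

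Polar coordinates $(r,\varphi)$ refer to the plane under discussion. The Riesz measure of a subharmonic function is its Laplacian divided by $2\pi$. See [Ran95] for harmonic replacement, the maximum principle and the two-constants theorem.

Terms $o(\cdot)$ refer to $n\to\infty$ unless another limit is indicated. In Sections 4 and 5 they are uniform in the function $f$ and the index $j$.
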